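# Reflected Brownian motion in polyhedra beyond semimartingales, and the heavy traffic limit of processor sharing networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for weak existence and uniqueness of obliquely reflected Brownian motion in a convex polyhedron of any dimension. We assume only that no direction of reflection is tangent to the face on which it acts. The process need not be a semimartingale, and no Skorokhod map need exist. This extends the planar theorem of Varadhan and Williams and the semimartingale theorems of Taylor, Dai and Williams. As an application, we prove a heavy traffic limit theorem for multiclass networks of generalized processor sharing stations with feedback.

## 1. Introduction

Ramanan and Reiman [14, 15] proved heavy traffic limit theorems for a single station under generalized processor sharing (GPS), and named networks of such stations as a further target. Their limits are reflected Brownian motions (RBMs) that need not be semimartingales. Beyond the plane, there has been no general existence and uniqueness theory for such processes. The best previous results known to me are these.

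* In a planar wedge, Varadhan and Williams [19] found an exponent $\alpha$ such that an RBM spending zero time at the corner exists if and only if $\alpha<2$. It is then unique. Kwon and Williams [10] and Costantini and Kurtz [6] treat higher-dimensional domains with one singular point.
* In an orthant, a *semimartingale* RBM exists if and only if the reflection matrix is completely-$\mathcal S$, and it is then unique (Reiman and Williams [16], Taylor and Williams [18]). Dai and Williams [7] extended existence and uniqueness to polyhedra. The heavy traffic framework of Bramson [3] and Williams [20] rests on this condition, which GPS violates.
* Ramanan [13] constructed non-semimartingale RBMs when the extended Skorokhod map is Lipschitz. For GPS with feedback, Dupuis and Ramanan [8] proved Lipschitz continuity of the Skorokhod map for one four-class network, under conditions on its parameters.

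Atar and Budhiraja [1] state the extension of the Varadhan–Williams theorem to orthants and polyhedral cones in dimension $d\ge3$ as an open problem.

### 1.1 Definitions

Let $G\subset\mathbb R^d$ be a convex polyhedron with nonempty interior $G^\circ$. Faces are taken relatively open, so they partition $G$, and $G^\circ$ is one of them. A face $F'\neq F$ is *above* $F$ if $F\subset\overline{F'}$. The *star* $\operatorname{St}F$ is the union of $F$ and the faces above it. It is open in $G$. Let $T_F$ be the tangent cone of $G$ along $F$, and let $L_F=T_F\cap(-T_F)$ be the space of directions tangent to $F$.

A *reflection field* assigns a closed convex cone $D_F$ to each face, with $D_{G^\circ}=\{0\}$ and $D_{F'}\subset D_F$ when $F'$ is above $F$. Each $T_F$ inherits a reflection field. Our standing assumption is
$$D_F\cap L_F=\{0\}\quad\text{for every face }F.\tag{T}$$

A càdlàg pair $(z,\eta)$, with $z$ taking values in $G$, is *admissible* if
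$$\eta(t)-\eta(s)\in D_F\quad\text{whenever}\quad\overline{z([s,t])}\subset\operatorname{St}F .$$
For continuous paths this is the extended Skorokhod problem of [13]: $\eta(t)-\eta(s)$ lies in the closed convex hull of the cones of the faces visited during $[s,t]$. To see this, cut $[s,t]$ into finitely many intervals, on each of which $z$ stays in the star of a face that it visits. In particular, admissibility of continuous paths is a local property.

Fix $b\in\mathbb R^d$ and a positive definite matrix $\Sigma$. As in Kang and Ramanan [9], an *RBM from $x$* is a pair $(Z,X)$ of continuous adapted processes with $Z_0=X_0=x$ such that:

1. $X$ is a Brownian motion in the given filtration, with drift $b$ and covariance $\Sigma$;
2. $(Z,Z-X)$ is a.s. admissible;
3. $Z$ a.s. spends zero Lebesgue time on $\partial G$.

The problem is *well posed* if, from every $x\in G$, an RBM exists and its law is unique.

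### 1.2 The classification

On $T_F$ put $r(x)=\operatorname{dist}(x,L_F)$. Let $\tau_0$ be the hitting time of $L_F$, and let $\tau_\rho=\inf\{t:r(Z_t)\ge\rho\}$ for $\rho>0$. We define *good* faces by descending induction on dimension. The interior is good, and the induction step is part of the theorem.

**Theorem 1.** *Assume* (T).

(a) *Suppose all faces above the boundary face $F$ are good. Then the driftless RBM in $T_F$, stopped at $\tau_0$, exists and is unique in law. There is $\alpha_F\in[0,\infty)$ such that*
$$P_x(\tau_\rho<\tau_0)\asymp (r(x)/\rho)^{\alpha_F}\qquad\text{uniformly in }0<r(x)\le\rho.\tag{1}$$
*Call such a face $F$ good if*

* (i) $D_F\cap T_F^\circ\ne\emptyset$;
* (ii) $\alpha_F<2$;
* (iii) *if $\alpha_F=1$, then $\operatorname{span}(D_F)\cap L_F=\{0\}$.*

(b) *The problem in $G$ is well posed if and only if every face is good. The RBM is then strong Markov, and its law is continuous in the starting point. If* (i) *or* (ii) *fails at $F$, no RBM starts from $F$.*

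The number $2^{-\alpha_F}$ is the principal eigenvalue of a kernel on the cross-section of $T_F$. At the corner of a wedge, $\alpha_F$ is the positive part of the Varadhan–Williams exponent.

Now suppose only that each facet $i$ carries a direction $d_i$ with positive inward normal component. Call the directions *nondegenerate* if, for each face $F$ of positive dimension, the directions of the facets whose closures contain $F$ span a linear complement $D_F$ of $L_F$. At vertices put $D_F=\mathbb R^d$. Nondegeneracy is automatic for $d=2$ and generic for simple polyhedra. In an orthant it says that the proper principal minors of the reflection matrix are nonzero.

Let $\mathcal Lf=\langle b,\nabla f\rangle+\frac12\operatorname{tr}(\Sigma\nabla^2f)$. The *submartingale problem* asks for a continuous process $Z$ in $G$, spending zero time on $\partial G$, such that $f(Z_t)-\int_0^t\mathcal Lf(Z_s)ds$ is a submartingale for every $f\in C_b^2(G)$ satisfying:

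* $\langle d_i,\nabla f\rangle\ge0$ on facet $i$;
* $\nabla f\perp D_F$ near each face $F$ of codimension at least two.

In a wedge these are the test functions of [19].

**Corollary 2.** *For nondegenerate directions, the solutions of the submartingale problem are exactly the laws of the processes $Z$ in RBMs. The problem is well posed if and only if $\alpha_F<2$ for every boundary face.*

This answers the question in [1] for nondegenerate directions. Degenerate directions are covered by Theorem 1 when cones satisfying (T) can be chosen; I make no claim otherwise. The exponents are not explicit in general, but the next criterion is purely geometric. Write $\operatorname{lin}D=D\cap(-D)$.

**Theorem 3.** *Suppose that every boundary face satisfies* (i) *and*
$$D_F\cap(-T_F)=\{0\}.\tag{S}$$
*Suppose also that $\operatorname{span}(D_F)\cap L_F=\{0\}$ whenever $\operatorname{lin}D_F+L_F$ is a hyperplane. This last condition is automatic if $\dim D_F\le\operatorname{codim}F$. Then the problem is well posed for all $b$ and $\Sigma$, and requirement 3 in the definition of an RBM follows from requirements 1 and 2.*

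The data of [18] and [7] satisfy these hypotheses with pointed cones. Here the cones may contain lines.

### 1.3 GPS networks

Finitely many classes are partitioned into stations $\sigma$. Class $i$ has a base weight $w_i\ge0$, with $\sum_{i\in\sigma}w_i=1$, and a redistribution weight $\beta_i>0$. The first job of a nonempty class $i\in\sigma$ is served at the rate used in [15], namely
$$w_i+\beta_i\ell_\sigma,\qquad \ell_\sigma=\sum_{j\in\sigma\text{ empty}}w_j\Big/\sum_{j\in\sigma\text{ nonempty}}\beta_j .$$

Class $i$ service times are i.i.d. with mean $1/\mu_i$ and finite positive variance. Routing is Markovian, with a matrix $P$ of spectral radius less than one. In the $n$th network, class $i$ either has no external arrivals ($a_i^n=a_i=0$), or has interarrival times $u_i(k)/a_i^n$ with $a_i^n\to a_i>0$. The $u_i(k)$ are i.i.d. with mean one and finite variance. All these sequences are independent, all times are positive, and $\sqrt n(a^n-a)\to\hat a$.

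Assume $\lambda=(\mathrm{Id}-P^\top)^{-1}a>0$, and put
$$\gamma_i=\lambda_i/\mu_i,\qquad\rho_\sigma=\sum_{i\in\sigma}\gamma_i,\qquad\kappa_i=(\gamma_i-w_i)/\beta_i .$$
Assume $\max_\sigma\rho_\sigma=1$. Stations with $\rho_\sigma=1$ are *bottlenecks*. A class is *critical* if it maximizes $\kappa_i$ within a bottleneck. Let $\mathcal K$ be the set of critical classes and $\mathcal S$ its complement.

Call the network *ordered* if the classes can be given integer ranks such that:

* (R1) $P_{ji}>0$ implies $\operatorname{rk}j\le\operatorname{rk}i$;
* (R2) critical classes at the same station have equal rank;
* (R3) if $i,j$ share a station, $\kappa_j<\kappa_i$ and $\kappa_i\ge0$, then $\operatorname{rk}j<\operatorname{rk}i$.

This is modelled on the "consistent relative session treatment" of Parekh and Gallager [12]. It covers two main families.

* **Arbitrary routing** with rate-proportional weights $w_i=\gamma_i/\rho_\sigma$. Use a constant rank.
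* **Arbitrary weights** in a feedforward network. Rank by station and then by $\kappa_i$. One station is the model of [15], with renewal input.

**Theorem 4.** *Let the network be ordered. Suppose its initial queue lengths are deterministic, with $n^{-1/2}Q^n(0)\to(z,0)\in\mathbb R_+^{\mathcal K}\times\mathbb R^{\mathcal S}$. Then*
$$n^{-1/2}Q^n(n\,\cdot)\Rightarrow(Z,0),$$
*where $Z$ is the unique RBM in $\mathbb R_+^{\mathcal K}$ from $z$ with reflection field* (13) *and driving Brownian motion* (15).

Some hypothesis of this kind is needed. Weights $(1,0)$ give preemptive priority, so GPS networks include the unstable network of Rybko and Stolyar [17].

**Sources of the method.** Induction over faces and excision of small excursions come from [10, 18]. Lemma 5 extends the oscillation inequalities of [2, 7], and a planar form of its dichotomy appears in [1]. Lemma 9 uses a contraction argument for killed chains like those of [4, 6]. Step 2 of Section 4 uses Widman's hole-filling trick.

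## 2. Oscillation and localization

By a linear change of variables and Girsanov's theorem on finite horizons, we may take $b=0$ and $\Sigma=\mathrm{Id}$ in proving Theorems 1 and 3. Write $X=Z_0+W$ and $\eta=Z-X$. Positive constants $c,C$ may change from line to line. Balls $B(y,\rho)$ are closed.

We need two geometric facts.

* For a boundary face $F$ there is $\theta\in(0,\frac12)$ such that, for each $y\in T_F\setminus L_F$, the set $B(y,\theta r(y))\cap T_F$ lies in the star of a face above $L_F$. This follows from compactness, scaling and translation along $L_F$.
* There is $\delta>0$ such that each $B(y,\delta)\cap G$, $y\in G$, lies in a star. Indeed, if some constraints defining $G$ are never active together, the sum of their slacks has a positive minimum on $G$, by linear programming.

**Lemma 5.** *There are $C,\omega_0>0$ with the following property. If $(z,\eta)$ is admissible, the jumps of $z$ have size at most $\varepsilon$, and $\omega:=\operatorname{Osc}(z-\eta,[s,t])+\varepsilon\le\omega_0$, then $\operatorname{Osc}(z,[s,t])\le C\omega$. In the cones $T_F$, no restriction on $\omega$ is needed.*

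*Proof.* We may assume $\omega>0$. Suppose the claim holds in $T_{F'}$ with constant $C'$, and that the ball of radius $(C'+2)\omega$ about $z(u)$ meets the state space only in $\operatorname{St}F'$. Then
$$\operatorname{Osc}(z,[u,t])\le C'\omega .\tag{2}$$
Indeed, $z$ cannot leave this ball without first moving more than $C'\omega$ while still inside it.

For $T_F$ we induct on codimension, the case of $\mathbb R^d$ being trivial. Let $C'$ work for all faces above $F$, and let $\Pi$ be the orthogonal projection onto $L_F^\perp$. Let $u$ be the first time in $[s,t]$, if any, at which $\theta r(z)\ge(C'+2)\omega$. Before $u$ we have $|\Pi z|\le C\omega$, the jump at $u$ is at most $\omega$, and (2) applies afterwards. Thus $\Pi z$, and hence $\Pi\eta$, oscillates by at most $C\omega$. By (T) and compactness,
$$|v|\le C|\Pi v|\qquad(v\in D_F).\tag{3}$$
All increments of $\eta$ lie in $D_F$, so the claim follows. For general $G$, apply (2) with $u=s$ and $\omega_0=\delta/(C'+2)$. ∎

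**Lemma 6.** *Suppose $(Z^n,X^n)$ satisfy requirements 1 and 2, where $Z^n$ may have jumps of size at most $\varepsilon_n\to0$ and $Z_0^n=X_0^n\to x$. Then the sequence is tight, and its limits are continuous and satisfy requirements 1 and 2. They are RBMs if, for all $t$,*
$$\lim_{a\downarrow0}\limsup_n E\int_0^t1\{\operatorname{dist}(Z^n_s,\partial G)<a\}\,ds=0.$$

*Proof.* Lemma 5 gives tightness and continuity. Independence of Brownian increments from the past is preserved by weak limits. So is admissibility, because stars are open and the cones are closed. Finally, the displayed occupation time is lower semicontinuous in the path. ∎

Say that $F$ has *property* (H) if the problem in $T_F$ is well posed and
$$\lim_{a\downarrow0}\sup_xE_x\int_0^t1\{\operatorname{dist}(Z_s,\partial T_F)<a\}\,ds=0\quad\text{for all }t.\tag{4}$$
By Lemma 6 the laws are then continuous in $x$. The interior has (H). We shall prove by induction that every good face has (H).

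We use two standard facts about weak solutions [11, Chapter 6]. An RBM shifted to a stopping time and conditioned on the past is an RBM. A stopped RBM can be continued by a Borel family of RBMs.

**Lemma 7.** *Consider either of the following situations.*

(a) *Every face of $G$ has* (H). *Put $\zeta=\infty$ and $\delta(y)=\delta$.*

(b) *$G=T_F$, and every face above $F$ has* (H). *Put $\zeta=\tau_0$ and $\delta(y)=\theta r(y)$.*

*Then the RBM from $y$ stopped at $\zeta$ exists and has a unique law $P_y$. These laws form a Borel, strong Markov family. There are nondecreasing functions $\psi,\varphi$, tending to $0$ at $0$, such that for $h\le1$ and $a<\delta(y)/2$,*
$$P_y\big(Z\text{ leaves }B(y,\delta(y)/2)\text{ by time }h\big)\le\psi(h/\delta(y)^2),\tag{5}$$
$$\frac1hE_y\int_0^h1\{\operatorname{dist}(Z_s,\partial G)<a\}\,ds\le\psi(h/\delta(y)^2)+\frac{\varphi(a)}h.\tag{6}$$
*These bounds hold however $Z$ is continued after leaving $B(y,\delta(y))$.*

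*Proof.* Inside $B(y,\delta(y))$ the data agree with those of a translate of some $T_{F'}$, where $F'$ has (H) and can be chosen measurably in $y$. An RBM stopped at the boundary of this ball can be continued in that cone. Hence the stopped process exists and has a unique law. Lemma 5 and Brownian scaling give (5). Then (4), applied in the finitely many cones $T_{F'}$, gives (6).

Let $\sigma_0=0$, and let $\sigma_{k+1}$ be the first time after $\sigma_k$ at which $Z$ has moved a distance $\delta(Z_{\sigma_k})$. Concatenation and conditioning give existence and uniqueness before $\sigma_\infty=\lim\sigma_k$. If $\sigma_\infty<\infty$, Lemma 5 shows that $Z$ has a limit at that time, so $\delta(Z_{\sigma_k})\to0$. This is impossible in (a), and in (b) it puts the limit in $L_F$. Thus $\sigma_\infty=\zeta$. Uniqueness and measurability give the strong Markov property. ∎

## 3. The exponent

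In Sections 3 and 4, fix a boundary face $F$ such that all faces above it have (H). Write $T,L,D$ for $T_F,L_F,D_F$. Let $\Pi$ project orthogonally onto $L^\perp$, and put
$$S=\{y\in T\cap L^\perp:|y|=1\}.$$
Fix $x_0\in S\cap T^\circ$. By uniqueness, the stopped laws $P_y$ respect Brownian scaling and translation along $L$.

**Lemma 8.** *Let $0\le\kappa\le\frac14$ and $M\ge2$, and let $\sigma$ be the exit time from $\{\kappa<r<M\}$. For a bounded, Borel, $L$-invariant $g\ge0$, put $u(y)=E_y[g(Z_\sigma);\sigma<\infty]$. Then for every $\epsilon>0$,*
$$c\,u(x_0)\le u(y)\le C_\epsilon u(x_0)+\epsilon\sup g\qquad(y\in S),$$
*with constants independent of $\kappa,M,g$. If $\kappa>0$, then $\sup_yE_y\sigma<\infty$.*

*Proof.* Put $A_a=\{x\in T:\frac12\le r(x)\le\frac32,\ \operatorname{dist}(x,\partial T)\ge a\}$. In (5) and (6), choose first $h$ and then $a$ small. From any $y\in S$, with probability at least $1-\epsilon$, the process then hits $A_a$ by time $1$ and before leaving $\{\frac12\le r\le\frac32\}$.

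In $T^\circ$ the process is a Brownian motion. So $u$ is harmonic and $L$-invariant on the connected open set $T^\circ\cap\{\frac14<r<2\}$. Since $A_a$ is compact modulo $L$, Harnack's inequality makes $u$ comparable to $u(x_0)$ on $A_a$. The strong Markov property gives the upper bound, and with $\epsilon=\frac12$ the lower bound.

Let $\kappa>0$. From any $y$ with $\kappa<r(y)<M$, the process reaches $r(y)A_a$ within bounded time with probability at least $\frac12$. From there, with probability bounded below, Brownian motion follows the outward ray inside $T^\circ$ and passes $r=M$ within unit time. Hence $\sigma$ has uniformly geometric tails. ∎

Define a sub-Markov kernel on $S$ by
$$K(y,\cdot)=P_y(\tfrac12\Pi Z_{\tau_2}\in\cdot\,,\ \tau_2<\tau_0).$$
Then $h_n(y):=K^n1(y)=P_y(\tau_{2^n}<\tau_0)$. The measure $\nu=K(x_0,\cdot)$ charges every nonempty open subset of $S\cap T^\circ$, since Brownian motion can get there without leaving $T^\circ$. Let $\mathcal M_n$ be the set of probability measures of the form $mK^n$, with $m$ a finite measure.

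**Lemma 9.** *There are $p\in(0,1]$ and a probability measure $\pi\ge c\nu$ with $\pi K=p\pi$, such that $h_n\asymp p^n$ uniformly on $S$. The sets $\mathcal M_n$ shrink to $\pi$ in total variation.*

*Proof.* Lemma 8 gives $c\,\nu g\le Kg\le C_\epsilon\nu g+\epsilon\sup g$ for $g\ge0$. In particular $q=\inf K1>0$, and $qh_n\le h_{n+1}\le h_n$. With $\epsilon=q/2$ we get
$$q\sup h_n\le C\nu h_n+\tfrac q2\sup h_n.$$
Also $\inf h_n\ge\inf h_{n+1}\ge c\,\nu h_n$. Hence $\sup h_n\asymp\nu h_n\asymp\inf h_n$.

The Markov kernels $K_n(y,dz)=K(y,dz)h_{n-1}(z)/h_n(y)$ therefore satisfy
$$K_n(y,dz)\ge c\,\frac{h_{n-1}(z)\nu(dz)}{\nu h_{n-1}},\qquad K_nK_{n-1}\cdots K_1(y,\cdot)=\frac{K^n(y,\cdot)}{h_n(y)} .$$
Each $K_n$ contracts total variation by a factor $1-c$. Every element of $\mathcal M_n$ is a mixture of the measures $K^n(y,\cdot)/h_n(y)$, so $\operatorname{diam}\mathcal M_n\le(1-c)^n$.

The sets $\mathcal M_n$ decrease, so they shrink to a probability measure $\pi$. The continuous map $m\mapsto mK/mK1$ sends $\mathcal M_n$ into $\mathcal M_{n+1}$, so it fixes $\pi$. Put $p=\pi K1$. Then $\pi\ge\pi K\ge c\nu$ and $\pi h_n=p^n$, which gives $h_n\asymp p^n$. ∎

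Put $\alpha=\alpha_F=-\log_2p$. Scaling and monotonicity in $\rho$ give (1).

Call a càdlàg adapted process in $T$ an *extension* if, after any stopping time at which it is at some $y\notin L$, it has conditional law $P_y$ until it or its left limit reaches $L$. Every RBM in $T$ is an extension. So is the stopped process.

**Lemma 10.** *If $\alpha<2$, every extension spends expected time at most $C\rho^2$ off $L$ before $\tau_\rho$.*

*Proof.* Let $c$ be the lower constant in Lemma 8. By (1), choose $M\ge2$ with $cP_{x_0}(\tau_M<\tau_0)>2M^{-2}$. For small $\kappa>0$, monotone convergence and Lemma 8 give
$$\inf_{y\in S}P_y(r\text{ reaches }M\text{ before }\kappa)\ge2M^{-2}.$$

Fix $\varepsilon>0$. Let $t(\rho)$ be the supremum, over all extensions, of the expected time spent in $\{r\ge\varepsilon\}$ before $\tau_\rho$. Then $t(\varepsilon)=0$.

Split the path before $\tau_{M\rho}$ into rounds. In each round, wait until $r\ge\rho$, and then until $r\notin(\kappa\rho,M\rho)$. By Lemma 8 and scaling, a round contributes at most $t(\rho)+C\rho^2$ in conditional mean. Another round is needed with conditional probability at most $1-2M^{-2}$. Therefore
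$$t(M\rho)\le\tfrac12M^2\big(t(\rho)+C\rho^2\big).$$
By induction, $t(\rho)\le C\rho^2$ for $\rho=M^k\varepsilon$. Now fix $\rho$ and let $\varepsilon=M^{-k}\rho\to0$. ∎

## 4. Starting on the face

For a continuous extension started in $L$, an *$\varepsilon$-trial* begins when $r$ reaches $\varepsilon$ for the first time since the last visit to $L$. It ends at the next visit to $L$, if any. The intervals outside the trials are *gaps*. By continuity, only finitely many trials begin in bounded time.

### Step 1. If $\alpha\ge2$, a continuous extension started in $L$ stays in $L$

By scaling, it suffices to prove that $\tau_1=\infty$ a.s. Let $\zeta_k$ be the total time before $\tau_1$ spent in $2^{-k}$-trials, each counted until it ends or reaches $2^{1-k}$. These sets of times are disjoint for different $k$. Hence $\zeta_k\to0$ on $\{\tau_1<\infty\}$.

Fix $a>0$ and put $n_k=\lfloor a4^k\rfloor$. By (1), the probability that one of the first $n_k$ trials reaches $r=1$ is at most $Ca$. If none does and $\tau_1<\infty$, then all $n_k$ trials occur before $\tau_1$.

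By (5), each trial contributes at least $c4^{-k}$ with conditional probability at least $\frac12$. By comparison with a binomial variable, the probability that all $n_k$ trials occur and contribute less than $ca/4$ in total tends to zero. Thus $P(\tau_1<\infty)\le Ca$ for every $a>0$.

### Step 2. Existence

For the rest of this section assume (i) and $\alpha<2$. Choose $u\in D\cap T^\circ$ with $r(u)=1$.

Construct $Z^\varepsilon$ by following the laws $P_y$ and jumping by $\varepsilon u$ whenever $L$ is reached. If the starting point $x$ is in $L$, start from $x+\varepsilon u$. The times between jumps are i.i.d. and positive, so there is no explosion. The process is an extension that spends no time in $L$. It is admissible, because its jumps start in $L$ and belong to $D$.

Put
$$g(\rho)=E\int_0^\infty e^{-s}1\{r(Z_s^\varepsilon)\le\rho\}\,ds,$$
and let $\varepsilon\le\rho\le1$. Let $a_j$ and $b_j$ be the alternating times of entering $\{r\le\rho\}$ and of next reaching $r=2\rho$. By Lemma 10, $b_j-a_j$ has conditional mean at most $C\rho^2$. Using Jensen's inequality for the second bound,
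$$g(\rho)\le C\rho^2E\sum_je^{-a_j}\le C\rho^2E\sum_je^{-b_j}.$$
By (5), after each $b_j$ the process stays in $\{\rho<r\le4\rho\}$ for time $c\rho^2$ with conditional probability at least $\frac12$. These stays are disjoint. So $g(4\rho)-g(\rho)\ge c\,g(\rho)$. Since $g\le1$,
$$g(4^{-k})\le(1+c)^{-k}\qquad\text{whenever }4^{-k}\ge\varepsilon .$$

Let $\rho=4^{-k}\ge\varepsilon$. Apply (6) on $[s,s+h]$ when $r(Z^\varepsilon_s)>\rho$, and integrate over $s\in[0,t]$. For $a<\theta\rho/2$ this gives
$$E\int_0^t1\{\operatorname{dist}(Z^\varepsilon_s,\partial T)<a\}\,ds\le h+e^t(1+c)^{-k}+t\,\psi\Big(\frac h{\theta^2\rho^2}\Big)+\frac{t\varphi(a)}h.\tag{7}$$
The right side does not depend on $x$ or $\varepsilon$. It is made small by choosing $k$, then $h$, then $a$. By Lemma 6, the limit points as $\varepsilon\to0$ are RBMs from $x$, and they satisfy (7). Thus (H) will follow from uniqueness.

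### Step 3. The exit law

Let $Z$ be any RBM in $T$ started in $L$. Since it spends zero time in $L$, Lemma 10 gives $\tau_\rho<\infty$ a.s.

Take $\varepsilon=2^{-k}\rho$. Let $m$ be the expected counting measure of the initial points $\Pi Z/\varepsilon$ of the $\varepsilon$-trials that begin by $\tau_\rho$. Exactly one of these trials reaches $r=\rho$. So $\Pi Z_{\tau_\rho}/\rho$ has law $mK^k$, and $mh_k=1$. This holds for every $k$, so Lemma 9 gives
$$\Pi Z_{\tau_\rho}/\rho\sim\pi,\qquad E\,\#\{\varepsilon\text{-trials begun by }\tau_\rho\}\asymp(\rho/\varepsilon)^\alpha.\tag{8}$$
In particular, given the past at the start of any gap, $\Pi Z/\varepsilon$ has law $\pi$ at its end.

### Step 4. If $\alpha>1$, then $D$ is a linear space

Suppose $\Pi D\ne L^\perp$. Then some nonzero linear form $f$ vanishes on $L$ and is nonnegative on $D$. For an RBM started in $L$, the process $f(Z_{t\wedge\tau_1})$ is a bounded submartingale.

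Since $\pi\ge c\nu$, there is $a>0$ with $\pi(|f|>a)>0$. During each gap, with this conditional probability, $f(Z)$ passes from $0$ to outside $[-a\varepsilon,a\varepsilon]$. By (8), the expected number of such passages before $\tau_1$ is at least $c\varepsilon^{-\alpha}$, for $\varepsilon=2^{-k}$. Doob's upcrossing inequality bounds it by $C/\varepsilon$. Hence $\alpha\le1$.

So if $\alpha>1$, then $\Pi D=L^\perp$. Given $v\in D$, choose $v'\in D$ with $\Pi v'=-\Pi v$. Then $v+v'\in D\cap L=\{0\}$. Thus $D=-D$.

### Step 5. Uniqueness under (iii)

By (iii), (T) and Step 4, either $\alpha<1$ or $\operatorname{span}(D)\cap L=\{0\}$. By Lemma 7 it suffices to consider an RBM started in $L$.

Take $\varepsilon=2^{-k}$. For each $\varepsilon$-trial, record the initial value of $\Pi Z$, the duration, and the paths of increments of $Z$ and $W$. By Step 3, Lemma 7 and translation invariance along $L$, the law of this sequence of records is the same for all RBMs.

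Let $H$ be the indicator of the union of the trials. Put $W^\varepsilon=\int H\,dW$ and $\eta^\varepsilon=\int H\,d\eta$. Both are finite sums of increments. Deleting the gaps from the time axis turns $(\Pi Z,W^\varepsilon,\eta^\varepsilon)$ into a fixed measurable function of the records, whose law is therefore determined.

The time deleted before $t$ is at most $\int_0^t1\{r(Z_s)\le\varepsilon\}ds$, which tends to zero a.s. So the time changes tend to the identity, and $W^\varepsilon\to W$ locally uniformly in probability. Hence the law of $(\Pi Z,W)$ is determined.

It remains to determine the motion along $L$. If $\operatorname{span}(D)\cap L=\{0\}$, then $\eta$ is a fixed linear function of $\Pi\eta=\Pi Z-\Pi W$, and we are done.

Suppose instead that $\alpha<1$. The difference $\eta-\eta^\varepsilon$ is a sum of increments over gaps, so it lies in $D$. Each gap starts in $L$ and stays in $\{r\le\varepsilon\}$. By (3),
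$$|\eta_t-\eta^\varepsilon_t|\le C\varepsilon\,\#\{\text{gaps begun by }t\}+C|W_t-W_t^\varepsilon| .$$
By (8), the supremum of the first term over $t\le\tau_{2^j}$ has mean $O(\varepsilon^{1-\alpha})$, for each fixed $j$. Since $\tau_{2^j}\to\infty$, we get $\eta^\varepsilon\to\eta$ locally uniformly in probability. The law of $(W,\eta)$ is again determined.

### Step 6. Non-uniqueness if (iii) fails

Let $\alpha=1$ and $0\ne v\in\operatorname{span}(D)\cap L$. Choose $u$ in Step 2 in the relative interior of $D$, and shrink $v$ so that $u+v\in D$. Start from $0$, and let $N^\varepsilon_t$ count the jumps of $Z^\varepsilon$, including the initial displacement.

The process $Z^\varepsilon+\varepsilon N^\varepsilon v$ is the approximation built with $u+v$ in place of $u$. A joint subsequential limit therefore gives two RBMs, $Z$ and $Z'=Z+\Lambda v$, with $\Lambda\ge0$.

After a jump, $Z^\varepsilon$ reaches $r=1$ before $L$ with probability at most $C\varepsilon$. Also $E\tau_1\le C$ by Lemma 10. So there are $a,t>0$ with $P(\varepsilon N_t^\varepsilon\ge a)\ge\frac12$ for all small $\varepsilon$, and hence $P(\Lambda_t\ge a)\ge\frac12$. Thus $\langle v,Z'_t\rangle\ge\langle v,Z_t\rangle$, strictly with positive probability, and the two laws differ.

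## 5. Proof of Theorem 1

By descending induction, Steps 2 and 5 show that every good face has (H). Lemmas 7 and 9 then give part (a).

If all faces are good, Lemma 7(a) gives well-posedness and the strong Markov property. Summing (6) over intervals of length $h$ gives (4) for $G$. Lemma 6 then gives continuity in the starting point.

Otherwise, take a face $F$ of maximal dimension that is not good, and let $x\in F$.

If (i) fails, there is a nonzero linear form $f$ with $f\ge0$ on $D_F$ and $f\le0$ on $T_F$. Requirements 1 and 2 would give $f(X_t-x)\le f(Z_t-x)\le0$ for all small $t$. This is impossible for a Brownian motion.

If (ii) fails, stop an RBM from $x$ at the boundary of a small ball, and translate by $-x$. Continue it in $T_F$ by the stopped laws $P_y$. The result is a continuous extension, so it never leaves $L_F$, by Step 1. This contradicts requirement 3.

If only (iii) fails, Step 6 gives two RBMs in $T_F$ whose laws differ before the exit from some ball. By scaling, the ball can be made arbitrarily small. Suppose the problem in $G$ were well posed. The RBM laws form a Borel set, so by the Lusin–Souslin theorem they would form a Borel family. Continuing the two stopped processes by this family would give two different RBMs from $x$, a contradiction. ∎

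## 6. Proofs of Theorem 3 and Corollary 2

### Proof of Theorem 3

Condition (S) implies (T). If $\dim D_F\le\operatorname{codim}F$ and $\operatorname{lin}D_F+L_F$ is a hyperplane, then $D_F$ is a linear space or half of one. Then $\operatorname{span}(D_F)=D_F\cup(-D_F)$, which meets $L_F$ only at $0$. This proves the assertion about dimensions.

Fix a boundary face and drop the subscript. By (S), the cone $D+T$ is closed and has lineality space $V=\operatorname{lin}D+L$. Also $V\cap T=L$. Choose a linear form $f$ in the relative interior of the dual cone of $D+T$. It vanishes on $V$ and is positive on $(D+T)\setminus V$. In particular, $f>0$ on $T\setminus L$.

While $Z$ stays in $\operatorname{St}F$, the process $f(Z)$ is a nondegenerate Brownian motion plus the nondecreasing process $f(\eta)$. Since $f$ is constant on $F$, the occupation times formula shows that $Z$ spends zero time in $F$. This proves the last assertion of the theorem.

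Now assume inductively that all faces above $F$ are good. Start the stopped process with law $\pi$, and put $\tau=\tau_0\wedge\tau_2$. Before $\tau$, the process $f(Z)$ is bounded and its increments dominate those of $f(W)$. So $\tau$ has geometric tails. Optional stopping and $\pi K=p\pi$ give
$$(2p-1)\,\pi f=E_\pi f(\eta_\tau)\ge0 .$$
Since $\pi f>0$, we have $\alpha\le1$.

Suppose $\alpha=1$. Then $f(\eta)=0$ up to $\tau$. By scaling and $\pi K=p\pi$, the same holds up to $\tau_0$. Thus $\eta\in V$, and until $\tau_0$ the projection of $Z$ onto $V^\perp$ is a Brownian motion started away from $0$. If $\dim V^\perp\ge2$, it never hits $0$, so $\tau_0=\infty$. Then $f(Z)$ is a Brownian motion that stays nonnegative forever, which is impossible. So $V$ is a hyperplane, and (iii) holds by hypothesis. Hence $F$ is good. ∎

### Proof of Corollary 2

Each $D_F$ is a linear complement of $L_F$, so (T), (i) and (iii) hold. It remains to identify the two formulations. Let $p_F$ be the projection along $D_F$ onto the affine hull of $F$.

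Let $(Z,X)$ be an RBM and $f$ a test function. Near a point of a face $F$ of codimension at least two, $f=f\circ p_F$, and $p_FZ$ has the same increments as $p_FX$. So Itô's formula holds there with no boundary term. Near a facet, $Z$ is the classical RBM, by uniqueness in a half-space, and the boundary term is nondecreasing. Hence $Z$ solves the submartingale problem.

For the converse, let $\mathcal H$ be the algebra of smooth compactly supported functions on $G$ with $\nabla f\perp D_F$ near $F$, for every face $F$. We claim that for each $y\in G$ there is $\chi\in\mathcal H$, equal to $1$ near $y$, with arbitrarily small support.

Use descending induction on the dimension of the face $F$ containing $y$; the interior is trivial. Let $\chi_0$ be a smooth cutoff at $y$ in the affine hull of $F$, with small support, and let $r$ be the distance to that hull. For small $a$, the compact set
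$$\{x\in G:p_Fx\in\operatorname{supp}\chi_0,\ r(x)=a\}$$
lies in faces above $F$. By induction, there are finitely many $\chi_j\in\mathcal H$, supported in $\{r>a/2\}$, such that $\prod_j(1-\chi_j)$ vanishes near this set. Then
$$\chi=(\chi_0\circ p_F)\,1\{r<a\}\prod_j(1-\chi_j)$$
proves the claim.

Now let $Z$ solve the submartingale problem. For $f\in\mathcal H$, the process $M^f=f(Z)-\int\mathcal Lf(Z)ds$ is a martingale. Applying this to $f^2$ shows that its bracket is $\int\langle\nabla f,\Sigma\nabla f\rangle(Z)ds$. In particular, $Z$ moves as a $(b,\Sigma)$ Brownian motion while in $G^\circ$. Define
$$X_t=Z_0+bt+\int_0^t1\{Z_s\in G^\circ\}(dZ_s-b\,ds),$$
taking an $L^2$ limit over compact subsets of $G^\circ$. Since $Z$ spends zero time on $\partial G$, Lévy's theorem shows that $X$ is a $(b,\Sigma)$ Brownian motion. For the same reason, $dM^f=\langle\nabla f(Z),dX-b\,dt\rangle$.

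Take $f=\chi g$, where $\chi$ is a cutoff at $y\in F$ supported in $\operatorname{St}F$, and $g$ is a linear form vanishing on $D_F$. Then $f\in\mathcal H$, so $g(Z-X)$ is constant while $Z$ stays near $y$. Countably many such neighbourhoods cover each face, so $(Z,Z-X)$ is admissible. ∎

### An explicit threshold in every dimension

Let $G=\mathbb R_+^d$ with $d\ge3$. Let the reflection matrix $R$ have diagonal entries $1$ and all other entries $-q$, where $\frac1{d-1}<q<\frac1{d-2}$. This matrix is not completely-$\mathcal S$. Put $k=q/((d-1)q-1)>1$. *The submartingale problem is well posed if and only if*
$$m:=k\,\mathbf 1^\top\Sigma\mathbf 1-\operatorname{tr}\Sigma>0.$$

Indeed, the proper principal submatrices of $R$ are positive definite with positive row sums. So Theorem 3 applies to each $T_F$, $F\ne\{0\}$, with the cones generated by the columns. The resulting processes are also RBMs for the larger cones of Corollary 2. By induction these faces are good, and before $\tau_0$ the process is a classical semimartingale RBM.

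The function $h(x)=k(\sum x_i)^2-|x|^2$ is positive on $G\setminus\{0\}$ and satisfies $\langle\nabla h,Re_i\rangle=-2(1+q)x_i$. Hence, for $b=0$, the process $h(Z_t)-mt$ is a martingale up to $\tau=\tau_0\wedge\tau_2$. Whenever $E_\pi\tau<\infty$, this gives
$$(4p-1)\pi h=mE_\pi\tau.$$
That mean is finite if $m\neq0$, because $h(Z)$ is bounded up to $\tau$. It is also finite if $\alpha<2$, by Lemma 10. So $\alpha<2$ exactly when $m>0$.

## 7. Proof of Theorem 4

Let $B_i(t)$ be the cumulative service given to class $i$, and let $N_i(t)$ count its departures. Thus $N_i$ is a renewal process evaluated at $B_i$. Let $E$ count external arrivals, let $\Phi_k(m)$ count the destinations of the first $m$ departures from class $k$, and let $P_k$ be row $k$ of $P$. Put
$$Y_i(t)=\gamma_it-B_i(t),\qquad R=(\mathrm{Id}-P^\top)\operatorname{diag}(\mu).$$
Flow balance gives $Q=X+RY$, where
$$X(t)=Q(0)+E(t)-at+\sum_k\big(\Phi_k(N_k(t))-P_k^\top N_k(t)\big)-(\mathrm{Id}-P^\top)\big(N(t)-\operatorname{diag}(\mu)B(t)\big).$$
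Hats denote the scaling $n^{-1/2}(\cdot)(nt)$ in the $n$th network. *C-tight* means tight with continuous limits. Each $B_i$ is 1-Lipschitz, so the functional central limit theorem shows that $\hat X$ is C-tight.

### 7.1 Tightness and state space collapse

When $Q_i>0$ and $i,j\in\sigma$, we have $\dot B_i=w_i+\beta_i\ell_\sigma$ and $\dot B_j\le w_j+\beta_j\ell_\sigma$. Hence
$$\frac{\dot Y_j}{\beta_j}-\frac{\dot Y_i}{\beta_i}\ge\kappa_j-\kappa_i,\qquad\sum_{j\in\sigma}\dot Y_j=\rho_\sigma-1.\tag{9}$$
At a bottleneck, $\sum_{j\in\sigma}Y_j$ is the idle time, so it is always nondecreasing.

Let $Q_i>0$. If $\kappa_i<0$, then $\dot Y_i\le\beta_i\kappa_i<0$. If $\kappa_i\ge0$, put $J=\{j\in\sigma:\kappa_j\ge\kappa_i\}$. Multiplying the inequality in (9) by $\beta_j$ and summing over $J$ gives
$$\frac{\sum_{j\in J}\beta_j}{\beta_i}\dot Y_i\le-(1-\rho_\sigma)-\sum_{j\in J}\beta_j(\kappa_j-\kappa_i)-\sum_{j\in\sigma\setminus J}\dot Y_j .$$
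By (R3), the classes in $\sigma\setminus J$ have lower rank than $i$.

We prove by induction on rank that each $\hat Y_i$ is C-tight, and that $\hat Q_i\Rightarrow0$ for $i\in\mathcal S$. Work on a fixed bounded time interval. Let $A$ be the set of classes of the current rank. Let $\omega(s,t)$ be the sum of the oscillations on $[s,t]$ of $\hat X$ and of the $\hat Y_j$ of lower rank. If $i\in A$ and $\hat Q_i>0$ on $(s,t)$, the bounds above give
$$\hat Y_i(t)-\hat Y_i(s)\le C\omega(s,t)-c_i\sqrt n\,(t-s),\tag{10}$$
where $c_i>0$ for $i\in\mathcal S$ and $c_i=0$ for $i\in\mathcal K$. With $U_i=\mu_i\hat Y_i$, we also have
$$\hat Q_i=\hat X_i+U_i-\sum_kP_{ki}U_k.\tag{11}$$
By (R1), no class of higher rank appears in this sum.

*Upper bounds.* Fix $s<t$. For $i\in A$ put $m_i=\sup_{u\in[s,t]}(U_i(u)-U_i(s))$. At any $u\in[s,t]$ with $\hat Q_i(u)=0$, equation (11) gives
$$U_i(u)-U_i(s)\le C\omega(s,t)+\sum_{k\in A}P_{ki}m_k.$$
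For other $u$, apply (10) from the start of the current busy period, or from $s$ if that is later. Since $U_i$ is continuous, we obtain $m\le C\omega(s,t)\mathbf 1+P_{AA}^\top m$. The matrix $P_{AA}$ is nonnegative with spectral radius less than one, so
$$U_i(t)-U_i(s)\le C\omega(s,t)\qquad(i\in A).\tag{12}$$

*Critical classes.* If $i\in A$ is critical, no class at its station has higher rank, by (R2) and (R3). Monotonicity of the idle time and (12) give $\hat Y_i(t)-\hat Y_i(s)\ge-C\omega(s,t)$. Hence $\hat Y_i$ is C-tight.

*The other classes.* Let $A'=A\cap\mathcal S$ and $V=(\mathrm{Id}-P_{A'A'}^\top)^{-1}\hat Q_{A'}$. Then $V\ge\hat Q_{A'}\ge0$. By (11) and what has been proved, $V-U_{A'}$ is C-tight. So $U_{A'}$ is bounded below in probability, and it is bounded above by (12). Then (10) shows that the longest busy period of a class in $A'$ has length $O_P(n^{-1/2})$.

Thus, for $i\in A'$, each time $t$ is preceded within $O_P(n^{-1/2})$ by a time $s$ with $\hat Q_i(s)=0$ or $s=0$. Recall that $\hat Q_i(0)\to0$. By (12), uniformly in $t$,
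$$V_i(t)\le V_i(s)+o_P(1)=\sum_{k\in A'}P_{ki}V_k(s)+o_P(1).$$
Taking suprema and inverting $\mathrm{Id}-P^\top_{A'A'}$ gives $V\Rightarrow0$. Therefore $\hat Q_{A'}\Rightarrow0$ and $U_{A'}$ is C-tight. This completes the induction.

### 7.2 The driving noise

Tightness of $\hat Y$ gives $B(nt)/n\to\gamma t$ and $N(nt)/n\to\lambda t$ in probability. Hence, up to $o_P(1)$, the process $\hat X(t)-\hat X(0)-\hat at$ is a fixed linear function of centred, scaled partial sums. These are the sums of the first $na_it$ interarrival times, and of the first $n\lambda_it$ service times and routing choices.

From now on, let $(Q,X,Y)$ be any limit point of $(\hat Q,\hat X,\hat Y)$. Then $X$ is a Brownian motion from $(z,0)$ with drift $\hat a$ and covariance
$$\operatorname{diag}(a_ic_i^a)+\sum_k\lambda_k\big(\operatorname{diag}(P_k)-P_k^\top P_k\big)+(\mathrm{Id}-P^\top)\operatorname{diag}(\lambda_ic_i^s)(\mathrm{Id}-P).$$
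Here $c_i^a$ and $c_i^s$ are the squared coefficients of variation of the interarrival and service times. The last term is positive definite.

Fix $t<t'$. With probability tending to one, the network up to time $nt$ is determined by the first $na_it'$ interarrival times and the first $n\lambda_it'$ service times and routing choices. These are independent of all later ones. So $(Q,X,Y)$ on $[0,t]$ is independent of the increments of $X$ after $t'$. Letting $t'\downarrow t$ shows that $X$ is a Brownian motion in the filtration of $(Q,X,Y)$.

### 7.3 The reflection field

Index the faces of $\mathbb R_+^{\mathcal K}$ by their sets $I\subset\mathcal K$ of vanishing coordinates. Let $C_I$ be the cone of vectors $y$ such that $(Ry)_{\mathcal S}=0$ and, at every bottleneck $\sigma$:

* $\sum_{j\in\sigma}y_j\ge0$, with equality unless $\sigma\cap\mathcal K\subset I$;
* $y_j/\beta_j\ge y_i/\beta_i$ for all $i,j\in\sigma\cap\mathcal K$ with $i\notin I$.

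Define the polyhedral cones
$$D_I=\{(Ry)_{\mathcal K}:y\in C_I\},\tag{13}$$
which increase with $I$. We claim that
$$y\in C_I,\quad(Ry)_I\le0\quad\Longrightarrow\quad y=0.\tag{14}$$

Suppose $y$ vanishes on all ranks below that of $A$. Take a critical class $i\in A\setminus I$, at station $\sigma$. By (R3), $\sum_{j\in\sigma\cap\mathcal K}y_j=0$. Since $y_i/\beta_i$ is minimal on $\sigma\cap\mathcal K$, we get $y_i\le0$. Every other $i\in A$ satisfies $\mu_iy_i\le\sum_{k\in A}P_{ki}\mu_ky_k$.

So the vector $m_i=(\mu_iy_i)^+$ satisfies $m\le P_{AA}^\top m$, and therefore $y_A\le0$. The station sums are nonnegative, so (R2) and (R3) force $y=0$ on $A\cap\mathcal K$. Then $(Ry)_{A\cap\mathcal S}=0$ forces $y_A=0$. This proves (14).

In particular, $D_\emptyset=\{0\}$ and (S) holds.

Let $\mathcal N$ be the space of vectors $y$ such that, at each bottleneck, $\sum_{j\in\sigma}y_j=0$ and $y_i/\beta_i$ is constant on $\sigma\cap\mathcal K$. Its dimension is $|\mathcal S|$. By (14) with $I=\emptyset$, the map $y\mapsto(Ry)_{\mathcal S}$ is a bijection from $\mathcal N$ onto $\mathbb R^{\mathcal S}$. Let $\Gamma$ be its inverse, and put
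$$\bar X=X_{\mathcal K}-(R\,\Gamma X_{\mathcal S})_{\mathcal K}.\tag{15}$$
This is a surjective linear image of $X$, so it is a nondegenerate Brownian motion from $z$.

At a bottleneck with $\sigma\cap\mathcal K\not\subset I$, a vector in $C_I$ has zero sum, and $y_i/\beta_i$ is constant on $(\sigma\cap\mathcal K)\setminus I$. These equations define a space of dimension $|\mathcal S|+|I|$ that contains $\mathcal N$. On this space, $(Ry)_{\mathcal S}=0$ therefore imposes $|\mathcal S|$ independent conditions. Hence $\dim D_I\le|I|$.

### 7.4 Identification of the limit

Put $Z=Q_{\mathcal K}$ and $\tilde Y=Y+\Gamma X_{\mathcal S}$. Since $Q_{\mathcal S}=0$,
$$(R\tilde Y)_{\mathcal S}=0,\qquad Z=\bar X+(R\tilde Y)_{\mathcal K}.$$

Use a Skorokhod representation of the convergent subsequence. Suppose $Z_i>0$ on $[s,t]$ for all $i\in\mathcal K\setminus I$. Then the same holds for $\hat Q_i$ when $n$ is large. By (9) and monotonicity of idle time, $\hat Y(t)-\hat Y(s)$ satisfies the two bottleneck conditions defining $C_I$. These conditions pass to the limit, and they are unchanged by adding an element of $\mathcal N$. So $\tilde Y(t)-\tilde Y(s)\in C_I$, and $(Z,Z-\bar X)$ is admissible.

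Thus every limit point satisfies requirements 1 and 2. Since $z$ is arbitrary, such a pair exists from every starting point. The proof in Section 5 that (i) is necessary used nothing more, so (i) holds.

All hypotheses of Theorem 3 are now verified. Every limit point is therefore the unique RBM from $z$, and the whole sequence converges. ∎

**Remark.** The extended Skorokhod map used in [14, 15] need not exist for these networks. Take routes $1\to2$ and $3\to4$, bottlenecks $\{1,4\}$ and $\{2,3\}$, and $w=\gamma$. At the face $\{Z_2=Z_4=0\}$, the transversal reflection matrix is
$$\begin{pmatrix}\mu_2&\mu_1\\ \mu_3&\mu_4\end{pmatrix}.$$
Suppose $\mu_1\mu_3>\mu_2\mu_4$, and take a linear input whose transversal velocity is minus the sum of the columns. Near this face, pushing on both facets gives a solution, and so does pushing on either one alone. Theorem 4 applies regardless.
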